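\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\cE{{\mathcal E}}
\newcommand\mm{{\mathfrak m}}
\newcommand\nn{{\mathfrak n}}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Cox{Cox}

\title[Cox rings of blow-ups at any number of points]{Cox rings of blow-ups of $\PP^2$ and $\PP^3$\\ at any number of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Cox ring of the blow-up of $\PP^2$ or $\PP^3$ at arbitrarily many very general points has generators of anticanonical degree at most one and relations of degree at most two. This extends the Batyrev--Popov conjecture, and its analogue for seven points in $\PP^3$, to rings which are not finitely generated. For nine points in $\PP^2$ and eight points in $\PP^3$ we obtain quadratic presentations of two classical counterexamples to Hilbert's fourteenth problem.
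\end{abstract}

\maketitle

{\small 2020 \textit{Mathematics Subject Classification}. 14C20, 14J26, 13A50, 13D02}

\section{Introduction}

We write $X_{k,d}$ for the blow-up of complex projective $d$-space at $k\geq d+2$ very general points. Its Cox ring is graded by the Picard group, and more coarsely by the \emph{anticanonical degree}
\[\deg\Big(m_0H-\sum_{i=1}^k m_iE_i\Big)=(d+1)m_0-\sum_{i=1}^k m_i .\]
Batyrev and Popov \cite{BP} showed that Cox rings of del Pezzo surfaces are generated in degree one, and they conjectured that the relations are generated by quadrics. The conjecture was proved in \cite{LV,TVV,SX}. The same statement holds for at most six points in $\PP^3$ by \cite{CT,SX}. For seven points the generators are due to Lesieutre and Park \cite{LP} and the relations to Belotti and Panizzut \cite{BelPan}, who computed a Khovanskii basis.

In dimensions two and three this exhausts the finitely generated cases. For larger $k$ the rings $\Cox(X_{k,d})$ are the counterexamples to Hilbert's fourteenth problem studied by Nagata \cite{Nagata} and Mukai \cite{Mukai}. In general even their Hilbert functions are unknown: for $d=2$ they are the subject of the Segre--Harbourne--Gimigliano--Hirschowitz conjecture. We show that the bounds of Batyrev and Popov hold nevertheless.

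\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $k\geq d+2$. The ring $\Cox(X_{k,d})$ is generated by sections of anticanonical degree at most one. The ideal of relations between minimal homogeneous generators is generated in anticanonical degree at most two. Both statements also hold for the subring spanned by the sections of nonnegative degree.
\end{theorem}

In the first case beyond finite generation there are no sections of negative degree, and the theorem takes the following form.

\begin{corollary}\label{cor:affine}
Let $(k,d)$ be $(9,2)$ or $(8,3)$. Let $R_0$ be the polynomial ring generated by the cubic, respectively by the two quadrics, through the points. Then
\[\Cox(X_{k,d})\simeq R_0[\,x_{G,j}\,]/I,\]
where $G$ runs through the Weyl orbit of $E_1$, the index $j$ runs through the nonnegative integers, and $I$ is generated by quadratic forms in the $x_{G,j}$ with coefficients in $R_0$.
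\end{corollary}

We follow the strategy of capturing variables introduced by Laface and Velasco \cite{LV} and developed by Testa, V\'arilly-Alvarado and Velasco \cite{TVV}. The new ingredient is a descent along the infinite Weyl orbit of $E_1$. It reduces the relations of a given multidegree of degree at least three to relations involving two coprime sections. The only linear systems that we need to control have nonnegative degree, so no conjecture on interpolation is used. We control them by moving the points to an elliptic curve, an idea of Harbourne \cite{Harbourne} which was carried over to $\PP^3$ by De Volder and Laface \cite{DVL,DVL2}. No computer calculation enters the new cases.

For generators on surfaces with nef anticanonical class, which include $X_{9,2}$, see the earlier work of Artebani and P\'erez Garbayo \cite{APG}. We do not list the generators of nonpositive degree for larger $k$, and we prove nothing for $d\geq 4$.

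Section \ref{sec:prelim} fixes the notation and recalls the results we use. In Section \ref{sec:jets} we study Hilbert functions and jets at the blown-up points. Theorem \ref{thm:main} is proved in Section \ref{sec:quad} and Corollary \ref{cor:affine} in Section \ref{sec:affine}.

\section{Preliminaries on Cox rings}\label{sec:prelim}

Theorem \ref{thm:main} is known in the finitely generated cases. From now on we assume
\[d\in\{2,3\},\qquad k\geq 11-d,\]
and we put $X=X_{k,d}$ and $R=\Cox(X)=\bigoplus_D R_D$, where $R_D=H^0(X,D)$.

\subsection{The Weyl group}
We abbreviate $D=m_0H-\sum m_iE_i$ as $(m_0;m_1,\dots,m_k)$, using exponents for repeated entries. The \emph{Mukai form}
\[(D,D')=(d-1)m_0m_0'-\sum_{i=1}^k m_im_i'\]
has signature $(1,k)$. The class $S=-K_X/(d-1)$ is $(3;1^k)$ or $(2;1^k)$, and $\deg D=(S,D)$. We also put $T=T(D)=m_0-m_1$. This number is nonnegative if $D$ is effective.

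The Weyl group $W$ is generated by the reflections in the simple roots
\[\alpha_0=H-E_1-\dots-E_{d+1},\qquad \alpha_j=E_j-E_{j+1}\quad(1\leq j<k).\]
A \emph{frame} is the image of the basis $H,E_1,\dots,E_k$ under an element of $W$. Every frame comes from an isomorphism in codimension one between $X$ and a blow-up of $\PP^d$ at very general points \cite{DO,Mukai}. Hence we may compute $R$ in any frame.

Let $\cE$ be the Weyl orbit of $E_1$. Each $G\in\cE$ has degree one and square $-1$. The space $R_G$ is spanned by a prime element $x_G$, and we write $x_i$ for $x_{E_i}$. Every prime divisor other than $G$ has nonnegative product with $G$. In particular,
\begin{equation}\label{eq:fixed}
(D,G)<0\quad\Longrightarrow\quad R_D=x_GR_{D-G}.
\end{equation}

\subsection{Standard classes}
Consider the rational classes
\[\omega_0=\frac{H}{d-1},\qquad \omega_j=\frac{\min(j,d+1)}{d-1}H-E_1-\dots-E_j\quad(1\leq j\leq k).\]
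We have $\omega_k=S$. The degree of $\omega_j$ is positive for $j\leq d$ and equals $11-d-j$ for $j>d$. Every class can be written as $D=\sum c_j\omega_j$, with $c_j=(D,\alpha_j)$ for $j<k$ and $c_k=m_k$. We call $D$ \emph{standard} if all $c_j\geq0$ and $T\geq 0$. By the usual theory of Coxeter groups, two frames in which $D$ is standard differ by a product of simple reflections fixing $D$.

Let $G=(\mu_0;\mu_1,\dots,\mu_k)\in\cE$ and $i>d$. Then $G-E_i=\sum_{j<k}b_j\alpha_j$, where $b_j=(\omega_j,G-E_i)$. Explicitly, $b_0=\mu_0$ and
\begin{equation}\label{eq:b}
b_j=\begin{cases}\sum_{l=1}^{j}(\mu_0-\mu_l)&\text{if }1\leq j\leq d,\\[2pt]
1+\sum_{l>j}\mu_l&\text{if }d<j<i,\\[2pt]
\sum_{l>j}\mu_l&\text{if }j\geq i.\end{cases}
\end{equation}
All these numbers are nonnegative, unless $G$ is one of $E_{i+1},\dots,E_k$.

\begin{lemma}\label{lem:adapted}
Let $E\in\cE$, and let $M$ be an effective class with $(M,G)\geq0$ for all $G\in\cE$. There is a frame, called \emph{adapted to $(M,E)$}, in which $M$ is standard and $(E,\alpha_j)\geq0$ whenever $(M,\alpha_j)=0$. In such a frame, let $i>d$ and $G\in\cE\setminus\{E_{i+1},\dots,E_k\}$. Then $(M,G)\geq(M,E_i)$, and equality implies $(E,G)\geq(E,E_i)$.
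\end{lemma}
\begin{proof}
Write $M=(m_0;m_1,\dots)$ and $E=(\mu_0;\mu_1,\dots)$. Choose a frame in which the pair of nonnegative integers $(m_0,\mu_0)$ is lexicographically minimal, and sort the pairs $(m_l,\mu_l)$ in decreasing lexicographic order. This frame is adapted, because the reflection in $\alpha_0$ adds $(M,\alpha_0)$ to $m_0$ and $(E,\alpha_0)$ to $\mu_0$. The last assertion holds since $G-E_i$ is a nonnegative combination of simple roots.
\end{proof}

\subsection{Known results}
We use two theorems from the literature.

\begin{theorem}[{\cite{BP}, \cite{LV}, \cite[Theorem 1.1 and Section 4]{TVV}}]\label{thm:TVV}
For $l\in\{7,8\}$ the ring $\Cox(X_{l,2})$ is generated in degree one, with quadratic relations. Moreover, $H^0(X_{7,2},-K)$ and $H^0(X_{8,2},-2K)$ are spanned by products of the sections of two $(-1)$-curves.
\end{theorem}

For $d=3$ put
\[\psi(D)=\binom{m_0+3}{3}-\sum_{i\geq1}\binom{m_i+2}{3}+\sum_{1\leq i<j}\binom{m_i+m_j-m_0+1}{3},\]
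where $\binom ab=0$ for $a<b$.

\begin{theorem}[\cite{DVL}]\label{thm:DVL}
If $d=3$ and $D$ is a standard class with at most eight nonzero multiplicities, then $h^0(X,D)=\psi(D)$.
\end{theorem}

\section{Hilbert functions and jets}\label{sec:jets}

\subsection{Points on an elliptic curve}
Let $C\subset\PP^d$ be a very general elliptic normal curve of degree $d+1$, and let $X'$ be the blow-up of $\PP^d$ at $k$ very general points $p_1,\dots,p_k$ of $C$. For $d=2$ put $Z=X'$. For $d=3$ let $Z\subset X'$ be the strict transform of a very general quadric containing $C$.

In both cases $Z$ is a blow-up of the plane at $k+d-2\geq9$ points, the curve $C$ is anticanonical, and $\Pic Z\to\Pic C$ is injective. In particular any eight of these points are in general position. On $Z$ and on other surfaces we write $e_j$ and $\eta_j$ for the classes $E_j$ and $\omega_j$.

For $d=3$ the map to the plane is the projection from $p_1$, and
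\begin{equation}\label{eq:restrict}
(m_0;m_1,\dots,m_k)|_Z=(2m_0-m_1;\,m_2,\dots,m_k,T,T).
\end{equation}
This preserves the form and the degree. As observed in \cite{DVL}, a standard class restricts to a class which is standard in a suitable frame. If $m_2+m_3\leq m_0$, it suffices to sort the multiplicities. Otherwise we first apply the Cremona transformation which replaces $m_2,m_3,T,T$ by
\[m_0-m_3,\quad m_0-m_2,\quad T,\quad 2m_0-m_1-m_2-m_3.\]
In that case these four numbers are at least $m_4$. We can always sort so that the curves $E_i\cap Z$ with $i\geq4$ have indices at least three.

Let $P=(n_0;n_1,n_2,\dots)$ be a standard class on $Z$ of nonnegative degree. Then $P\cdot\eta_j\geq0$ for all $j$, so $P^2\geq0$. It follows that
\begin{equation}\label{eq:square}
\text{standard classes of nonnegative degree on $X$ have nonnegative square.}
\end{equation}
In particular, no element of $\cE$ is standard.

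Let $I$ be a set of at most three indices, all at least three. For $0\leq t\leq n_3$ we define the \emph{truncations}
\[P_t=(n_0-3t;(n_1-t)_+,(n_2-t)_+,\dots),\qquad N_t=P_t-\sum_{i\in I_t}e_i,\]
where $a_+=\max(a,0)$ and $I_t=\{i\in I: n_i\geq t\}$. The classes $P_t$ are standard. The function $t\mapsto\deg P_t$ is concave, and it is nondecreasing for $t\leq n_9$. For $t\geq n_9$ the class $P_t$ is a sum of classes among $\eta_0,\dots,\eta_8$. Thus $\deg P_t\geq0$ for all $t$. Let $n_I$ be the second largest of the $n_i$ with $i\in I$, counted with repetition, and let $n_I=0$ if $|I|\leq1$.

\begin{lemma}\label{lem:plane}
Let $\tau\leq n_3$, and assume $\deg P\geq|I|$ and $\deg P_\tau\geq|I|$.
\begin{enumerate}
\item[(a)] If $H^1(Z,N_\tau)=0$, then $H^1(Z,N_t)=0$ for all $t\leq\tau$.
\item[(b)] If $\tau=\max(n_9,n_I)$, then $H^1(Z,N_t)=0$ for all $t\leq n_3$.
\end{enumerate}
In {\rm(b)} the assumption on $P_\tau$ is automatic when $n_I\leq n_9$.
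\end{lemma}
\begin{proof}
(a) For $t<\tau$ the class $N_t$ is nonzero, and it has nonnegative degree by concavity. So $H^1(C,N_t)=0$. The class $N_t-C$ is obtained from $N_{t+1}$ by adding distinct exceptional curves orthogonal to it, which does not change $H^1$. We conclude by descending induction.

(b) By (a) we may assume $t\geq\tau$. At most one index $i\in I$ has positive multiplicity in $P_t$. Put $B=P_t-e_i$ if there is one, and $B=P_t$ otherwise. The class $B$ comes from the del Pezzo surface of the first eight points.

We claim that $B$ is nef, a $(-1)$-curve, or $\eta_8-e_i$. Suppose that $i$ exists and $P_t\neq\eta_8$. Write $P_t=P'+P''$ with $P'\in\{\eta_0,\dots,\eta_7,2\eta_8\}$ and $P''$ standard. Then $P'-e_i$ is nef or it is a $(-1)$-curve $G$, and the latter requires $P'\in\{\eta_1,\eta_7,2\eta_8\}$. If $P'=\eta_1$, then $P''$ contains some $\eta_j$ with $j\geq3$, and $\eta_j\cdot G\geq1$. In the other two cases every $\eta_j$ is positive on $G$. Hence $G+P''$ is nef unless $P''=0$, as claimed.

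In all three cases $H^1(B)=0$. For $\eta_8-e_i$ this holds because it has no sections and $\chi=0$. The class $N_t$ imposes $r\leq3$ further simple points, which are very general on $C$. If $t=\tau$, then $r\leq\deg B$. If $t>\tau$, then either $r=0$, or $r=1$ and $B=P_t$.

It remains to see that the image of $H^0(B)$ in $H^0(C,B)$ has dimension at least $r$. If $B$ is nef and big, this dimension is $\deg B$ by Kawamata--Viehweg vanishing. If $B$ is $a\geq0$ times a conic class, it is $a+1\geq\min(3,2a)$. If $B$ is a $(-1)$-curve it is one, and if $B=\eta_8-e_i$ then $r=0$.
\end{proof}

\subsection{Hilbert functions}
Let $M=(m_0;m_1,\dots,m_k)$ be standard and let $i>d$. The \emph{jet} of a section of $M$ at $p_i$ is its restriction to $E_i$, a form of degree $m_i$. It vanishes exactly when $x_i$ divides the section.

For $d=2$ let $J_i(M)$ be the space of all these forms. For $d=3$ every section vanishes to order at least $m_i-T$ along the line $p_1p_i$. In this case we let $J_i(M)$ be the space of forms with multiplicity at least $m_i-T$ at the direction of that line. Thus jets always lie in $J_i(M)$.

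For $d=3$ and $t\leq\min(T,m_4)$ we put $M_t=(m_0-2t;(m_1-t)_+,\dots,(m_k-t)_+)$. This class is standard, and it restricts to the truncation $P_t$ of $P=M|_Z$.

\begin{lemma}\label{lem:hilb}
Let $M$ be standard of nonnegative degree. Then $h^0(X,M)=h^0(X',M)$, and this number is $\chi(M)$ for $d=2$ and $\psi(M)$ for $d=3$. For $d=3$ the restriction $H^0(X',M)\to H^0(Z,P)$ is bijective if $T=0$, and surjective if $m_4\geq1$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:plane} with $I=\emptyset$ gives $h^0(Z,P)=\chi(P)$. Together with semicontinuity this settles $d=2$.

Let $d=3$. If $T=0$, the sections of $M$ are cones with vertex $p_1$. So the restriction is bijective, and one checks that $\psi(M)=\chi(P)$. If $T$ and $m_4$ are positive, the kernel of the restriction is $H^0(X',M_1)$. In this case $\psi(M)=\psi(M_1)+\chi(P)$, because the last sum in $\psi$ is the same for $M$ and $M_1$.

The first eight points of $X'$ are very general in $\PP^3$. Starting from Theorem \ref{thm:DVL}, induction on the ninth multiplicity therefore gives $h^0(X',M)\leq\psi(M)$.

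For the opposite bound we start again from the first eight points and raise the remaining multiplicities by one at a time, in order. Raising $m_i$ lowers $h^0$ by at most
\[\dim J_i=\binom{m_i+2}{2}-\binom{m_i-T+1}{2}.\]
This is exactly the drop of $\psi$, since $m_j+m_i\leq m_0$ for $j\geq2$ in all the standard classes that occur. So $\psi(M)\leq h^0(X,M)\leq h^0(X',M)$, and equality holds. Surjectivity follows by comparing dimensions.
\end{proof}

\subsection{Independent jets}
We say that $I\subset\{d+1,\dots,k\}$ is \emph{independent} for $M$ if the jet map $H^0(M)\to\bigoplus_{i\in I}J_i(M)$ is surjective. We use the same letter for the corresponding set of indices on $Z$.

\begin{proposition}\label{prop:jets}
Let $M$ be standard, $P=M|_Z$ and $|I|\leq\min(3,\deg M)$. Assume that $H^1(Z,N_t)=0$ for $t=0$ if $d=2$, and for all $t\leq\min(T,m_4)$ if $d=3$. Then $I$ is independent for $M$, both on $X'$ and on $X$. This applies in particular if at least nine multiplicities of $P$ are greater than or equal to $n_I$.
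\end{proposition}
\begin{proof}
The kernel of the jet map is $H^0(M-\sum_{i\in I}E_i)$. By Lemma \ref{lem:hilb} and semicontinuity it is enough to work on $X'$, where the case $d=2$ is immediate. For $d=3$ we show by descending induction on $t$ that $I_t$ is independent for $M_t$. Note that the direction of $p_1p_i$ does not lie on the line $E_i\cap Z$.

If $t=T$, then sections restrict isomorphically to $Z$, and $J_i(M_t)$ restricts isomorphically to that line. So the claim follows from $H^1(Z,N_t)=0$.

If $t=m_4$, the jets are values at very general points of $C$. The hypothesis says that $H^0(Z,P_t)$ separates these points, so $|I_t|\leq\max(1,\deg M_t)$. The class $M_t$ is a sum of classes of planes through at most two of $p_1,p_2,p_3$. Its sections cut out on $C$ a space of dimension one if there is no summand, of dimension $\deg M_t$ if there is one, and of dimension at least three otherwise. Hence they separate the points as well.

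For smaller $t$, Lemma \ref{lem:hilb} and the hypothesis let us prescribe the restrictions of the jets to the lines $E_i\cap Z$. An element of $J_i(M_t)$ vanishing on this line is zero if $i\notin I_{t+1}$. Otherwise it is the equation of the line times an element of $J_i(M_{t+1})$. By induction, we can correct the remaining error by a multiple of the equation of $Z$.

The last assertion follows from Lemma \ref{lem:plane}(b).
\end{proof}

One family of classes needs separate care. We call $M$ a \emph{del Pezzo class} if $d=3$, $k\in\{8,9\}$, and $M=c_1\omega_1+c_k\omega_k$ is standard with $c_1>0$. Then $c_1$ is even and $T=m_k-c_1/2$.

\begin{proposition}\label{prop:pair}
Let $M$ be standard of degree at least two.
\begin{enumerate}
\item[(a)] If $M$ is not a del Pezzo class, then $\{i,k\}$ is independent for $d<i<k$, and $R_M=x_iR_{M-E_i}+x_kR_{M-E_k}$.
\item[(b)] If $M$ is a del Pezzo class, then $R_M=\sum_{i\geq4}x_iR_{M-E_i}$.
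\end{enumerate}
\end{proposition}
\begin{proof}
(a) By \eqref{eq:restrict}, nine multiplicities of $P$ are at least $m_k$, unless $d=3$, $k\leq9$ and $T<m_k$. In that case the truncation of $P$ at $\tau=m_k$ is supported on at most seven points. It is nonzero because $M$ is not a del Pezzo class, so its degree is at least two. Hence Lemma \ref{lem:plane}(b) and Proposition \ref{prop:jets} give independence in all cases. Given $f\in R_M$, choose $g$ with zero jet at $p_i$ and with the jet of $f$ at $p_k$. Then $x_i$ divides $g$ and $x_k$ divides $f-g$.

(b) There is $\tau\geq T$ such that $P_\tau=\eta_7$ if $k=8$, and $P_\tau=2\eta_8$ if $k=9$. This class comes from a very general del Pezzo surface. For each $(-1)$-curve $G$ on it, $P_\tau-G$ is a $(-1)$-curve too. The resulting products $q_G$ span $H^0(P_\tau)$ by Theorem \ref{thm:TVV}.

Consider the $q_G$ with $G$ in one frame. As the points are very general, the rank of a subset of them depends only on its cardinality. Since $h^0(P_\tau)\leq4$, any four have the same span as all of them. A Cremona reflection fixes at least four curves of the frame, so this span is independent of the frame. It is therefore all of $H^0(P_\tau)$. This proves
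\begin{equation}\label{eq:span}
H^0(Z,P_t)=\sum_{i\geq4}x_iH^0(Z,P_t-E_i|_Z)
\end{equation}
for $t=\tau$.

For $t<\tau$, Lemma \ref{lem:plane}(b) with one index shows that $H^0(Z,P_t-E_i|_Z)$ surjects onto $H^0(C,P_t-p_i)$. Two of these subspaces span $H^0(C,P_t)$, because $P_t-p_{k-1}-p_k$ is nontrivial and has nonnegative degree. So \eqref{eq:span} holds for all $t\leq\tau$, by descending induction.

Next, the restriction $H^0(X',M_t-E_i)\to H^0(Z,P_t-E_i|_Z)$ is surjective for $t\leq T$. For $t=T$ the sections are cones. For $t<T$ we lift a section to $H^0(X',M_t)$ by Lemma \ref{lem:hilb}. Its jet vanishes on $E_i\cap Z$, and we cancel it using the independence of $\{i\}$ for $M_{t+1}$.

Descending induction from $t=T$ now proves (b) on $X'$. By Lemma \ref{lem:hilb} and the independence of $\{i\}$, all spaces in (b) have the same dimensions on $X'$ and on $X$. So the statement passes to $X$.
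\end{proof}

\section{Quadratic generation for any number of points}\label{sec:quad}

Combining \eqref{eq:fixed}, Lemma \ref{lem:adapted} and Proposition \ref{prop:pair}, we obtain
\begin{equation}\label{eq:gen}
R_M=\sum_{G\in\cE}x_GR_{M-G}\qquad\text{whenever }\deg M\geq2.
\end{equation}
This will give the statement on generators. We now turn to the relations.

\subsection{Capturing variables}
Let $\mm=\bigoplus_{M\neq0}R_M$, and fix an effective class $D$ with $\deg D\geq3$. We study the multiplication map
\[\pi:(\mm\otimes_R\mm)_D\to R_D.\]
For $y\in R_F$ with $F\neq0$ and $\deg F\in\{0,1\}$, let $U(y)$ be the subspace $y\otimes R_{D-F}$ of the source. We write $U_G=U(x_G)$ and $U_i=U(x_i)$. The next lemma is a form of the capture moves and the stopping criterion of \cite{LV,TVV}.

\begin{lemma}\label{lem:capture}
Let $y,y_1,\dots,y_s$ be sections as above, and let $G\in\cE$.
\begin{enumerate}
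\item[(a)] The spaces $U_E$ with $E\in\cE$ span $(\mm\otimes_R\mm)_D$.
\item[(b)] If $R_{D-G}$ lies in the ideal $(y_1,\dots,y_s)$, then $U_G\subset\sum U(y_j)$.
\item[(c)] If $x_G$ does not divide $y$, then $\pi$ is injective on $U(y)+U_G$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a,b,c\in\mm$ we have $a\otimes bc=ab\otimes c=b\otimes ac$. This gives (b), since the cofactors have positive degree. It also gives (a): one factor of a homogeneous pure tensor has degree at least two, so \eqref{eq:gen} applies to it.

For (c), suppose $yu+x_Gv=0$. Then $u=x_Gw$ and $v=-yw$, where $w$ has positive degree. Hence $y\otimes u+x_G\otimes v=0$.
\end{proof}

\subsection{The last three points}

\begin{proposition}\label{prop:three}
Assume that $D$ is standard, with $T\geq1$ if $d=3$. Then $U_{k-2}\subset U_{k-1}+U_k$.
\end{proposition}
\begin{proof}
Suppose first that $I=\{k-2,k-1,k\}$ is independent for $D$. Arguing as in Proposition \ref{prop:pair}(a), we find that $R_{D-E_{k-2}}$ lies in the ideal $(x_{k-1},x_k)$, and Lemma \ref{lem:capture}(b) applies. By the last assertion of Proposition \ref{prop:jets}, only the following situations remain:
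\begin{enumerate}
\item[(i)] $d=2$, $k=9$ and $c_8\geq1$;
\item[(ii)] $d=3$, $k\leq9$, $T>m_k$ and $c_{k-1}\geq1$;
\item[(iii)] $d=3$, $k=10$, $T<m_9$ and $c_9\geq1$;
\item[(iv)] $d=3$, $k\leq9$ and $T\leq m_k$.
\end{enumerate}

In (i) and (ii) put $F=\omega_{k-1}$. In (iii) put $F=2\omega_1+\omega_9=(3;3,1^8,0)$, and note that $c_0\geq0$ gives $c_1\geq2(m_4-T)\geq2$. In these three cases $D-F$ is standard of degree at least two. Neither $D$ nor $D-F$ is a del Pezzo class, and $J_k(D-F)=J_k(D)$.

The jet at $p_k$ of a general $y\in R_F$ is a nonzero constant. For $i\in\{k-2,k-1\}$, independence of $\{i,k\}$ for $D-F$ therefore shows that $R_{D-E_i}\subset(y,x_k)$. So $U_{k-2}$ and $U_{k-1}$ lie in $U(y)+U_k$, on which $\pi$ is injective. The subspace $U_{k-1}+U_k$ already maps onto $R_D$, by Proposition \ref{prop:pair}(a). Hence it equals $U(y)+U_k$, and it contains $U_{k-2}$.

\smallskip
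Consider now (iv), and put $l=k-1$. Projection from $p_1$ gives a del Pezzo surface with $l$ blown-up points. Taking cones embeds its Picard lattice isometrically in $\Pic X$ and sends its simple roots to $\alpha_0,\alpha_2,\dots,\alpha_{k-1}$. In this way its $(-1)$-curves become elements of $\cE$, with $e_j=E_{j+1}$, and its frames give frames of $X$. We can write $D=B+TS$, where $B$ is the standard class $P_T$ on the surface. We have $\deg B\geq3$ for $l=7$ and $\deg B\geq4$ for $l=8$.

By Lemma \ref{lem:plane}(b), the set $I$ is independent if the truncation at $m_{k-1}$ has degree at least three. This truncation is supported on at most six points, so the only exceptions are $0$ and $\eta_1$. We may thus assume
\[B=\varepsilon\eta_1+a\eta_{l-1}+b\eta_l,\qquad\varepsilon\in\{0,1\}.\]
If $\varepsilon=1$ or $a\geq2$, then $B$ has a truncation in the first six rows of Table \ref{tab:base}. The classes in the last column have $H^1=0$: they are systems of conics through simple points, or empty systems with $\chi=0$. The vanishing persists if a simple point is omitted. So $I$ is independent, by Lemma \ref{lem:plane}(a) and Proposition \ref{prop:jets}.

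\begin{table}[ht]
\begin{tabular}{|c|c|c|c|c|}
\hline
$l$ & truncation & indices & after subtracting the $e_i$ & Cremona equivalent to\\
\hline
$7$ & $\eta_1+\eta_7$ & $5,6,7$ & $(4;2^4,1^3)$ & $(2;2,1^3)$\\
$7$ & $\eta_1+\eta_6$ & $5,6,7$ & $(4;2^3,1^4)$ & $(2;1^4)$\\
$7$ & $2\eta_6$ & $5,6,7$ & $(6;3^2,2^4,1)$ & $(2;1^3)$\\
$8$ & $\eta_1+2\eta_8$ & $6,7,8$ & $(7;3^4,2^4)$ & $(3;2^2,1^4)$\\
$8$ & $\eta_1+\eta_7$ & $6,7,8$ & $(4;2^3,1^5)$ & $(2;1^5)$\\
$8$ & $2\eta_7$ & $6,7,8$ & $(6;3^2,2^5,1)$ & $(2;2,1^3)$\\
\hline
$7$ & $\eta_6$ & $5,6$ & $(3;2^2,1^4)$ & $(3;2^2,1^4)$\\
$8$ & $\eta_7+\eta_8$ & $6,7$ & $(6;3^2,2^5,1)$ & $(2;2,1^3)$\\
\hline
\end{tabular}
\vspace{0.3cm}
\caption{Plane classes with vanishing $H^1$.}
\label{tab:base}
\end{table}

In the same way, the last two rows applied to $D-G$ give the following rule for a $(-1)$-curve $G$.
\begin{enumerate}
\item[($*$)] Suppose that in some frame of the surface $B-G=\eta_{l-1}+b'\eta_l$ with $b'\geq l-7$. Then $U_G\subset U_A+U_{A'}$, where $A$ and $A'$ are the curves of indices $l-2$ and $l-1$ in that frame.
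\end{enumerate}
Recall that any three disjoint $(-1)$-curves can be taken as the last three curves of a frame. We are left with $\varepsilon=0$ and $a\leq1$.

Let $a=0$, so that $b\geq2$ for $l=7$ and $b\geq4$ for $l=8$. Let $G^*$ be the image of $G$ under the Geiser or Bertini involution, that is, $\eta_7-G$ or $2\eta_8-G$. In a frame ending with $G^*$ we have $B-G=\eta_6+(b-2)\eta_7$ or $B-G=\eta_7+(b-3)\eta_8$. By ($*$), we get $U_G\subset U_A+U_{A'}$ whenever $A,A',G^*$ are pairwise disjoint. Hence
\[U_{e_{l-2}}\subset U_{e_1^*}+U_{e_2^*}\subset U_{e_{l-1}}+U_{e_l}.\]

Let $a=1$. We claim that $U_G\subset U_{G'}+U_{e_l}$ for all $(-1)$-curves $G,G'$ which are disjoint from $e_l$ and satisfy $G\cdot G'=1$.

If $l=7$, then $\eta_6-G$ is a conic class orthogonal to $G'$ and $e_7$. In a suitable frame ending with $G',e_7$ we have $B-G=\eta_1+b\eta_7$, and Proposition \ref{prop:pair}(a) applies to $D-G$.

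If $l=8$, then $b\geq2$ and $G''=\eta_7-G$ is a $(-1)$-curve disjoint from $G'$ and $e_8$. In a frame ending with $G',e_8,G''$ we have $B-G=\eta_7+(b-1)\eta_8$, and ($*$) applies.

To finish, let $L$ be the line through the points of indices $l-2$ and $l-1$, and apply the claim to $(e_{l-2},L)$ and to $(L,e_{l-1})$.
\end{proof}

\subsection{Descent along the Weyl orbit}
Assume that $\varphi(G)=(D,G)$ is nonnegative for all $G\in\cE$. We call $E\in\cE$ \emph{low} if at most two elements $G\in\cE$ satisfy $\varphi(G)<\varphi(E)$. In a frame where $D$ is standard, \eqref{eq:b} shows that this means $\varphi(E)\leq\varphi(E_{k-2})$.

\begin{proposition}\label{prop:descent}
If $E$ is not low, then $U_E$ is contained in the sum of the spaces $U_G$ with $\varphi(G)<\varphi(E)$.
\end{proposition}
\begin{proof}
We may assume that $M=D-E$ is effective.

\smallskip
\emph{Step 1: $(M,G)<0$ for some $G\in\cE$.} Then $G\neq E$, we have $U_E\subset U_G$, and $c=(E,G)\geq\varphi(G)+1$. The class $E+G$ is nonnegative on every prime divisor, hence on the effective class $N=D-E-G$. So
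\[\varphi(E)+\varphi(G)\geq2(c-1)\geq2\varphi(G).\]
We are done unless $\varphi(E)=\varphi(G)=c-1$. In that case $c\geq2$, since $E$ is not low, and $N$ is orthogonal to $E$ and $G$.

If $(N,G')<0$ for some $G'\in\cE$, then $N-G'$ is effective. This forces $(E+G,G')=0$ and $\varphi(G')<0$, which is impossible. So $N$ is standard in some frame. It has positive degree, and hence nonnegative square by \eqref{eq:square}. But $N$ is orthogonal to $E+G$, whose square $2c-2$ is positive. This contradicts the signature of the form.

From now on we work in a frame adapted to $(M,E)$. We write $M=\sum c_j\omega_j$, with multiplicities $m_j$, and $E=(\mu_0;\mu_1,\dots,\mu_k)$. For $i>d$, with $b_j$ as in \eqref{eq:b},
\begin{equation}\label{eq:diff}
\varphi(E)-\varphi(E_i)=\sum_{j<k}c_jb_j-\mu_i-1.
\end{equation}

\smallskip
\emph{Step 2: $M$ is a del Pezzo class.} If $E=E_k$, then $D$ is standard and $E$ is low. Otherwise, as $E$ is not standard, adaptedness forces $\mu_1<\mu_2$. Then $(E,\alpha_0)\geq0$ gives
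\begin{equation}\label{eq:u}
2b_1=2(\mu_0-\mu_1)\geq\mu_2-\mu_1+\mu_3+\mu_4>2\mu_4.
\end{equation}
Since $c_1\geq2$, the difference \eqref{eq:diff} is positive for every $i\geq4$. We conclude by Proposition \ref{prop:pair}(b) and Lemma \ref{lem:capture}(b).

\smallskip
\emph{Step 3: the general case.} By Proposition \ref{prop:pair}(a), it suffices to show that \eqref{eq:diff} is positive for $i=k-1$ and $i=k$. Suppose not, and let $i$ be the larger of these indices for which
\begin{equation}\label{eq:bad}
\sum_{j<k}c_jb_j\leq\mu_i+1.
\end{equation}
As $E$ is not low, there is $G\notin\{E,E_{k-1},E_k\}$ with
\[(M,G)+(E,G)=\varphi(G)<\varphi(E)\leq m_i+\mu_i.\]
By Lemma \ref{lem:adapted} this requires $(M,G)\geq m_i+1$. Since $(E,G)\geq0$, we obtain $\mu_i\geq2$.

In particular $E$ is not a hyperplane. Its product with the hyperplane through $p_1,\dots,p_{d-1},p_i$ is nonnegative, so $b_{d-1}\geq\mu_i$. By \eqref{eq:b}, it follows that $b_j\geq\mu_i$ for $j=0$ and for $d-1\leq j<i$.

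Let $j$ be the largest index with $d-1\leq j<i$ and $c_j>0$. If there is none, put $j=d-2$. Adaptedness gives $\mu_{j+1}\geq\dots\geq\mu_i\geq2$.

We claim that $c_0=0$. If $c_0>0$ and $j\geq d-1$, the left side of \eqref{eq:bad} is at least $2\mu_i$. If $c_0>0$ and $j=d-2$, then $\mu_0\leq\mu_i+1$, and $(E,E)=-1$ gives
\[(d-1)(\mu_i+1)^2+1\geq(i-d+2)\mu_i^2\geq6\mu_i^2.\]
Both are impossible for $\mu_i\geq2$. So $c_0=0$ and $(E,\alpha_0)\geq0$. Consequently $b_{d-1}\geq\mu_d+\mu_{d+1}$ and $b_d\geq\mu_0+\mu_{d+1}$, which excludes $j=d-1$ and $j=d$.

Suppose $j=d-2$. As $E$ is not standard, there is $l$ with $(E,\alpha_l)<0$, and then $c_l>0$. Either $d=3$ and $l=1$, or $l=i=k-1$. In the first case $c_1$ is even, because $m_0$ is an integer, and \eqref{eq:u} contradicts \eqref{eq:bad}. In the second case $b_{k-1}=\mu_k>\mu_i$, so \eqref{eq:bad} forces $c_{k-1}=1$ and $\mu_k=\mu_i+1$. Then $\varphi(E_k)=\varphi(E_{k-1})$, against the choice of $i$.

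Therefore $j>d$ and $b_j=1+\sum_{l>j}\mu_l$. Now \eqref{eq:bad} forces $j=i-1$, $c_j=1$ and $\mu_l=0$ for $l>i$, and all other terms on its left side vanish. Thus
\[M=c_1\omega_1+\omega_{i-1}+\sum_{l\geq i}c_l\omega_l,\]
where $c_1>0$ is possible only if $d=3$ and $\mu_0=\mu_1$.

If $c_1=0$, then $\deg M\geq2$ gives $i=10-d$. So $E$ is one of the $240$ exceptional classes on $X_{8,2}$ or one of the $126$ on $X_{7,3}$. If $c_1>0$, then $T(M)\geq0$ gives $c_1\leq2\sum_{l\geq i-1}c_l$. Hence $2\leq\deg M\leq\sum_{l\geq i-1}(10-l)c_l$, and $i\leq9$. So $E$ is the cone over a $(-1)$-curve on at most eight points.

In these well-known lists (see \cite{TVV,BelPan}), adaptedness and $\mu_i\geq2$ leave only the following vectors $(\mu_0;\mu_1,\dots,\mu_i)$:
\[\begin{array}{ll}
d=2: & (6;2^7,3),\ (3;1^6,0,2),\\[2pt]
d=3,\ c_1=0: & (4;2^6,3),\ (2;1^5,0,2),\\[2pt]
d=3,\ c_1>0: & (6;6,2^7,3),\ (3;3,1^6,0,2),\ (3;3,1^6,2).
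\end{array}\]
In each case $D=M+E$ is standard, after exchanging the indices $i-1$ and $i$ if $\mu_{i-1}=0$. In the resulting frame $E_i$ is among the last three exceptional divisors. Since $\varphi(E)\leq\varphi(E_i)$, the class $E$ is low, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $(k+1)m_0-\sum m_i$ is positive on nonzero effective classes, so Nakayama's lemma applies to graded $R$-modules. By \eqref{eq:gen}, minimal generators have degree at most one.

Write $R$ as the quotient of the polynomial ring on these generators by an ideal $I$, and let $\nn$ be the ideal of the variables. Then $I\subset\nn^2$. We must show that $I_D\subset\nn I$ when $\deg D\geq3$.

It suffices to prove that $\pi$ is injective. Indeed, write $f\in I_D$ as $\sum a_jb_j$ with $a_j,b_j\in\nn$. The tensor $\sum a_j\otimes b_j$ lies in the kernel of $\pi$, and the natural map $\mm\otimes_R\mm\to\nn^2/\nn I$ sends it to the class of $f$.

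If $(D,G)<0$ for some $G\in\cE$, then $(D-E,G)<0$ for every other $E\in\cE$. By \eqref{eq:fixed} and Lemma \ref{lem:capture}, the source of $\pi$ is $U_G$, on which $\pi$ is injective. So we may assume that $D$ is standard and nonnegative on $\cE$.

Suppose that $d=2$ or $T\geq1$. By Proposition \ref{prop:three},
\[U:=U_{k-1}+U_k=U_{k-2}+U_{k-1}+U_k.\]
Every simple reflection preserves the set of the last two, or the set of the last three, exceptional divisors. Hence $U$ is the same for all frames in which $D$ is standard.

Let $E$ be low, and choose a frame adapted to $(D,E)$. If $E\notin\{E_{k-1},E_k\}$, then Lemma \ref{lem:adapted} with $G=E$ and $i=k-2$ gives $-1\geq(E,E_{k-2})$, so $E=E_{k-2}$. In any case $U_E\subset U$. By Proposition \ref{prop:descent} and induction on $\varphi(E)$, the same inclusion holds for every $E\in\cE$. Parts (a) and (c) of Lemma \ref{lem:capture} now show that $\pi$ is injective.

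It remains to treat $d=3$ and $T=0$. Every effective summand of $D$ then has $T=0$. The sections of such classes are the cones with vertex $p_1$, and they form the ring $\Cox(X_{k-1,2})$, with the same degree. So $I_D\subset\nn I$ follows from the case $d=2$ if $k\geq10$, and from Theorem \ref{thm:TVV} if $k\leq9$.

Finally, all sections $x_G$ and $y$ used above have degree zero or one, and all cofactors have positive degree. The same proof therefore applies to the subring spanned by the sections of nonnegative degree.
\end{proof}

\section{Nine points in $\PP^2$ and eight points in $\PP^3$}\label{sec:affine}

Let $k=11-d$. By \cite{Mukai}, the ring $R$ is the invariant ring of a linear action of $\mathbb G_a^6$ on $\CC^{18}$ or of $\mathbb G_a^4$ on $\CC^{16}$, and it is not finitely generated.

\begin{proof}[Proof of Corollary \ref{cor:affine}]
Here $\deg S=0$, and all other $\omega_j$ have positive degree. By \eqref{eq:fixed} and Lemma \ref{lem:adapted}, every effective class is a sum of elements of $\cE$ and of a class which is standard in some frame. So there is no effective class of negative degree, and those of degree zero are the multiples of $S$.

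The standard integral classes of degree one are $\omega_{k-1}+jS=E_k+(j+1)S$. Hence the effective classes of degree one are the $G+jS$ with $G\in\cE$ and $j\geq0$. They are pairwise distinct, because the square of $G+jS$ is $2j-1$. Lemma \ref{lem:hilb} gives
\[h^0(jS)=\binom{j+d-2}{d-2},\qquad h^0(G+jS)=\binom{j+d-1}{d-1}.\]
By the first formula, the part of degree zero is the polynomial ring $R_0$ in $d-1$ variables. These variables form a regular sequence in the factorial ring $R$, so $R$ is a free $R_0$-module.

By the second formula, the module $\bigoplus_jR_{G+jS}$ has Hilbert series $(1-q)^{-d}$. It therefore has exactly one basis element $x_{G,j}$ for each $j\geq0$. By Theorem \ref{thm:main} these elements generate $R$ over $R_0$, with relations generated in degree at most two. Since they form a basis, there are no relations of degree zero or one.
\end{proof}

\end{document}
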